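\documentclass[11pt]{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\rk}{rk}

\title{On the number of regular simplices with many vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Write $S^k_d(n)$ for the largest number of regular $(k-1)$-simplices with vertices in an $n$-point subset of $\RR^d$. Clemen and Liu found the order of the second term of $S^k_{2r+1}(n)$ for $3\leq k\leq r$. We extend their theorem to simplices with more than $r$ vertices, showing that
\[S^k_{2r+1}(n)=\binom{r}{k}\left(\frac{n}{r}\right)^k+\Theta\left(n^{\min\{k,r+1\}-2/3}\right)\]
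for all $3\leq k\leq 2r-2$, and for all $3\leq k\leq 2r$ once $r\geq71$. The new upper bound holds for similar copies of an arbitrary simplex and has a counterpart in even dimensions. It follows that the conjecture of Erd\H{o}s and Purdy and of Agarwal and Sharir on congruent simplices is true for all but finitely many pairs $(k,d)$. The proof combines polynomial partitioning with linear programming and linear algebra.
\end{abstract}

\maketitle

\section{Introduction}
How many copies of a given configuration can $n$ points in $\RR^d$ contain? For two points at a prescribed distance this is the unit-distance problem of Erd\H{o}s~\cite{Er46}, and Erd\H{o}s and Purdy~\cite{EP75,EP76} asked the same question for triangles and simplices. A regular $(k-1)$-simplex consists of $k$ points whose pairwise distances are all equal; the common distance is not prescribed. We write $S^k_d(n)$ for the largest number of such simplices in an $n$-point subset of $\RR^d$. Clemen, Dumitrescu, and Liu~\cite{CDL26} found its asymptotic value for $d\geq2k\geq6$. In odd dimensions, the order of the second term was then determined as well.

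\begin{theorem}[Clemen--Liu~\cite{CL26}]
\label{old}
For fixed $r\geq k\geq3$,
\[S^k_{2r+1}(n)=\binom{r}{k}\left(\frac{n}{r}\right)^k+\Theta(n^{k-2/3}).\]
\end{theorem}

When $k\leq r$, a positive proportion of all $k$-subsets can be regular simplices, and the proof of Theorem~\ref{old} rests on stability results for dense hypergraphs. When $k>r$, the binomial coefficient vanishes and the problem becomes sparse. Our main result gives the order of magnitude in this range.

\begin{theorem}
\label{main}
Let $3\leq k\leq2r$ be fixed integers with $k\leq2r-2$ or $r\geq71$. Then
\[S^k_{2r+1}(n)=\binom{r}{k}\left(\frac{n}{r}\right)^k+\Theta\left(n^{\min\{k,r+1\}-2/3}\right).\]
Moreover, if $r<k\leq 2r$, and $k\leq2r-3$ or $r\geq71$, then $S^k_{2r}(n)=\Theta(n^r)$.
\end{theorem}

Thus the formula of Theorem~\ref{old} remains true for $k=r+1$, and for larger $k$ the order stays at $n^{r+1/3}$. The case $k\leq r$ of Theorem~\ref{main} is quoted from~\cite{CL26}, and the lower bounds come from the known Lenz construction. Our contribution is the upper bound for $k>r$.

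This bound is related to an older problem. Put
\[f(d)=\begin{cases}d/2&\text{if $d$ is even,}\\ d/2-1/6&\text{if $d$ is odd.}\end{cases}\]
A conjecture of Erd\H{o}s and Purdy and of Agarwal and Sharir~\cite{AS02}, as formulated in~\cite[Conjecture~1]{FK21}, says that for $d\geq4$ and $k\leq d$, any $n$ points in $\RR^d$ span $O(n^{f(d)})$ \emph{congruent} copies of a simplex with $k$ vertices. Agarwal and Sharir verified it, up to a factor $n^\eps$, in several cases with $d\leq7$. The best general bound we know of is $O(n^{5d/8+k/8+\eps})$, due to Frankl and Kupavskii~\cite{FK21}. They also proved the conjecture for $(k,d)=(4,7)$, and up to a factor $n^\eps$ for $k=\lfloor d/2\rfloor+1$. Their bound for \emph{similar} copies, which is the notion relevant to $S^k_d(n)$, is larger by a factor $n^2$. We obtain the conjectured bound even for similar copies.

\begin{theorem}
\label{similar}
Let $d\geq4$, and let $\Delta$ be a simplex with $k$ vertices, $2\leq k\leq d+1$. The number of simplices similar to $\Delta$ spanned by $n$ points in $\RR^d$ is
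\begin{enumerate}[(i)]
\item $O(n^{f(d)})$ if $k\leq d-3$;
\item $O(n^{f(d)})$ for every $k$ if $d\geq142$;
\item $O(n^{kd/(d+k-2)+\eps})$ for every $\eps>0$ if $d-2\leq k\leq d$.
\end{enumerate}
The implied constants depend only on $d$ and, in (iii), on $\eps$.
\end{theorem}

The conjecture therefore holds except possibly when $d\leq141$ and $d-2\leq k\leq d$. We do not settle these finitely many cases, and we have not optimized the number $142$. Item (iii) gives $S^4_6(n)=O(n^{3+\eps})$, which is sharp up to $\eps$. It also gives $S^3_5(n)=O(n^{5/2+\eps})$, improving the bound $O(n^{8/3})$ of Agarwal, Apfelbaum, Purdy, and Sharir~\cite{AAPS07}. We do not claim that item (ii) is sharp for $k=d+1$, or for odd $k=d$.

The outline of our proof comes from~\cite{AS02} and~\cite{FK21}. One partitions space repeatedly, records which pairs of vertices are confined to orthogonal flats, and reads off the exponent from a linear program. We use partitioning polynomials of bounded degree, in the manner of Solymosi and Tao~\cite{ST12}, in place of cuttings. There are three new ingredients. First, we bound the linear program sharply. We choose its variables by minimizing a quadratic form, a device reminiscent of Motzkin and Straus~\cite{MS65}, and then count dimensions greedily. Second, we partition with respect to the size of the simplex as well as its vertices. Third, we prove a stronger estimate for families in which every vertex can be replaced in many ways. This allows us to add the last few vertices at no cost.

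Section~\ref{sec:prelim} fixes the terminology and recalls the tools we need. The linear program is analyzed in Section~\ref{sec:structure}, and Theorems~\ref{main} and~\ref{similar} are deduced in Section~\ref{sec:number}.

\section{Preliminaries}
\label{sec:prelim}
\subsection{Families and their weights}
Implied constants may always depend on $d$ and $k$. We count tuples $x=(x_1,\dots,x_k)\in(\RR^d)^k$ in a set $\Sigma$ of one of two kinds.
\begin{itemize}
\item In the \emph{similar case}, $k\geq2$ and affinely independent points $z_1,\dots,z_k$ are given. The set $\Sigma$ consists of all $x$ for which some $s>0$ satisfies $\|x_i-x_j\|^2=s\|z_i-z_j\|^2$ for all $i,j$. The \emph{scale} $s$ is a quadratic polynomial in any two of the $x_i$. We put $D=d+1$.
\item In the \emph{centered case}, $\Sigma$ consists of all $x$ with a given, possibly singular, Gram matrix $(\langle x_i,x_j\rangle)$. We put $s=1$ and $D=d$.
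\end{itemize}

Let $x_{-i}$ be the tuple $x$ with its $i$-th entry deleted, and write $\pi_i(x)=x_i$ and $\pi_{-i}(x)=x_{-i}$. A \emph{family} is a finite non-empty set $\cF\subseteq\Sigma$. An \emph{$i$-fiber} of $\cF$ is a non-empty fiber of $\pi_{-i}$ on $\cF$. Let $M_i(\cF)$ be the smallest size of an $i$-fiber, and let $N(\cF)=\max_i|\pi_i(\cF)|$. Clearly $M_i(\cF)\leq N(\cF)$ and $M_i(\cF)\leq|\cF|/|\pi_{-i}(\cF)|$. If we project $\cF$ onto some of its entries, then $M_i$ does not decrease for any remaining index $i$.

Given a parameter $\eta\in\{0,1/13\}$, the \emph{weight} of $\cF$ is
\[w(\cF)=|\cF|\cdot\min_{E\subseteq[k],\ |E|\leq\lceil d/2\rceil}\ \prod_{i\in[k]\setminus E}M_i(\cF)^\eta.\]
For $\eta=0$ this is just $|\cF|$. The value $\eta=1/13$ is needed only for Theorem~\ref{similar}(ii).

\begin{lemma}
\label{prune}
Let $\cG\subseteq\cF$ be families and $\alpha,\alpha_1,\dots,\alpha_k\in(0,1]$. Suppose that $|\cG|\geq\alpha|\cF|$ and $|\cG|/|\pi_{-i}(\cG)|\geq\alpha_iM_i(\cF)$ for all $i$. Then some family $\cG'\subseteq\cG$ satisfies
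\[w(\cG')=\Omega\big(\alpha(\alpha_1\cdots\alpha_k)^\eta\, w(\cF)\big).\]
If $|\cG|\geq\alpha|\cF|$, then one may always take $\alpha_i=\alpha$.
\end{lemma}
\begin{proof}
Starting from $\cG$, repeatedly delete an $i$-fiber with fewer than $|\cG|/(2k|\pi_{-i}(\cG)|)$ tuples, for any $i$. At most $|\pi_{-i}(\cG)|$ fibers are deleted in direction $i$. So the remaining family $\cG'$ has $|\cG'|\geq|\cG|/2$ and $M_i(\cG')\geq\alpha_iM_i(\cF)/(2k)$. The last assertion follows from $|\pi_{-i}(\cG)|\leq|\cF|/M_i(\cF)$.
\end{proof}

\subsection{Results from real algebraic and incidence geometry}
A semialgebraic set has \emph{complexity} at most $\beta$ if it is a Boolean combination of at most $\beta$ polynomial inequalities of degree at most $\beta$. We use the following standard facts; see~\cite[Chapter~2]{BCR98} and~\cite[Section~2]{Za18}. A set of bounded complexity has projections of bounded complexity. It lies in a real variety of the same dimension defined by polynomials of bounded degree. It is also a union of boundedly many connected analytic submanifolds, each semialgebraic of bounded complexity. None of these bounds depends on the coefficients of the defining polynomials.

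A \emph{list} is a map whose components are some of the following $kd+1$ functions: the coordinates of $x_1,\dots,x_k$, and $s$. For example, $x_i$, $x_{-i}$, and $(x_i,s)$ are lists.

\begin{definition}
A \emph{stratum} is a connected semialgebraic analytic submanifold $V$ of $(\RR^d)^k$, contained in $\Sigma$, on which every list has constant rank.
\end{definition}

\begin{lemma}
\label{strata}
A subset of $\Sigma$ of complexity at most $\beta$ is a union of $O_\beta(1)$ strata of complexity $O_\beta(1)$.
\end{lemma}
\begin{proof}
We use induction on the dimension, and may assume that the set is a connected analytic manifold. By analyticity, the points at which some list has less than its maximal rank form a set of smaller dimension, and this set has bounded complexity. Decompose its complement into connected analytic manifolds. Those of full dimension are strata, and the induction hypothesis applies to everything else.
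\end{proof}

\begin{lemma}[Guth--Katz~\cite{GK15}, Barone--Basu~\cite{BB12}]
\label{partition}
Let $P$ be a finite multiset in $\RR^e$ and $u\geq1$. There is a non-zero polynomial $g$ of degree at most $u$ such that each connected component of $\{g\neq0\}$ contains $O_e(|P|u^{-e})$ points of $P$. A semialgebraic set of dimension at most $e'$ and complexity at most $\beta$ meets $O_{e,\beta}(u^{e'})$ of these components. In particular, there are $O_e(u^e)$ components.
\end{lemma}

The first part is stated in~\cite{GK15} for sets, and its proof by repeated ham sandwich cuts applies to multisets without change. The second part is the main theorem of~\cite{BB12}, applied to a variety of the same dimension containing the given set.

\begin{lemma}[\cite{CEGSW90,EHP89}]
\label{sphere}
Among $n$ points on the unit sphere in $\RR^3$, any given positive distance occurs $O(n^{4/3})$ times, with an absolute constant. There are $n$-point subsets of this sphere with $\Omega(n^{4/3})$ orthogonal pairs.
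\end{lemma}

\subsection{Ranks and prices}
Fix a stratum $V$. For lists $\phi$ and $\psi$, let $\rk(\phi)$ be the rank of $\phi$ on $V$, and put
\[\rk(\phi\mid\psi)=\rk(\phi,\psi)-\rk(\psi),\qquad I(\phi;\psi)=\rk(\phi)-\rk(\phi\mid\psi).\]
These are ranks of sets of covectors at a point of $V$, so they obey the usual rules of linear algebra. In particular, $I$ is symmetric and non-negative. By the constant rank theorem, the image under $\phi$ of a fiber of $\psi|_V$ has dimension at most $\rk(\phi\mid\psi)$. We write
\[d_i=\rk(x_i),\qquad b_i=\rk(x_i\mid x_{-i}),\]
and call $V$ \emph{flexible} if $b_i\geq1$ for all $i$. The \emph{graph} $G$ of $V$ has vertex set $[k]$, and distinct $i,j$ are adjacent, written $i\sim j$, if $I(x_i;x_j)\geq1$.

\begin{definition}
The \emph{cost} of a list $\phi$ of positive rank is $c(\phi)=\rk(\phi)+\eta\sum_{i}\rk(\phi\mid x_{-i})$. The \emph{price} $p(V)$ of a flexible stratum is the minimum of $\sum_\phi\tau_\phi c(\phi)$ over all $\tau_\phi\geq0$ such that
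\begin{equation}
\label{primal}
\sum_\phi\tau_\phi I(\phi;x_j)\geq1\quad\text{for every }j\in[k].
\end{equation}
\end{definition}

The program is feasible because $I(x_j;x_j)=d_j\geq1$. For given $d$, $k$, and $\eta$, only finitely many such programs occur. We shall see in Lemma~\ref{round} that polynomial partitioning can shrink $N(\cF)$ by a factor of about $t$ while losing a factor of about $t^{p(V)}$ in weight.

\section{The structure of a stratum}
\label{sec:structure}
We work in four settings, each with a target exponent $\gamma$.
\begin{enumerate}[(A)]
\item The centered case, with $d\geq2$, $\eta\in\{0,1/13\}$, and $\gamma=f(d)$.
\item The similar case, with $d\geq4$, $k\leq d-3$, $\eta=0$, and $\gamma=f(d)$.
\item The similar case, with $d\geq142$, $k\leq d-5$, $\eta=1/13$, and $\gamma=f(d)$.
\item The similar case, with $d\geq4$, $k\leq d$, $\eta=0$, and any $\gamma>\max\{d/2,\,kd/(d+k-2)\}$.
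\end{enumerate}
Each setting is preserved when $k$ is decreased. The aim of this section is the following trichotomy.

\begin{theorem}
\label{structure}
In each of the settings (A)--(D), if $d\geq4$ and $k>d/2$, then every stratum $V$ has one of the following properties:
\begin{enumerate}[(1)]
\item $V$ is not flexible;
\item $s$ is constant on $V$ and $G$ is disconnected;
\item $p(V)<\gamma$.
\end{enumerate}
\end{theorem}

We begin with two geometric lemmas. Let $A_i$ be the linear span of the differences $x_i-x_i'$ with $x,x'\in V$. Fix a point $x\in V$, and let $T_i\subseteq A_i$ be the image under $\pi_i$ of the tangent space of $V$ at $x$. Thus $\dim T_i=d_i$. For non-empty $R\subseteq[k]$, let $W_R$ be the orthogonal complement of $\{x_i-x_j:i,j\in R\}$ in the similar case, and of $\{x_i:i\in R\}$ in the centered case.

\begin{lemma}
\label{orthogonal}
Let $i,j$ be distinct and non-adjacent, and suppose that $\rk(s\mid x_j)=0$. Then $\|x_i''-x_j'\|=\|x_i'-x_j'\|$ for all $x',x''\in V$. Consequently $A_i\perp A_j$ and $T_i\perp x_i-x_j$, and if $d_i\geq1$, then $\dim A_i\geq d_i+1$.
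\end{lemma}
\begin{proof}
Near $x$, the local images of $\pi_i$ and $\pi_j$ are manifolds of dimensions $d_i$ and $d_j$, and $(\pi_i,\pi_j)$ is a submersion to their product. Moreover, $s$ is locally a function of the $j$-th entry. So for $x',x''$ close to $x$, some point of $V$ has $i$-th entry $x_i''$, $j$-th entry $x'_j$, and the same scale as $x'$. This proves the identity near $(x,x)$. It extends to the connected manifold $V\times V$ by analyticity.

Thus every point of $\pi_j(V)$ is equidistant from all points of $\pi_i(V)$, which gives both orthogonality statements. Finally, $\pi_i(V)$ contains a $d_i$-dimensional manifold and lies on a sphere. Since a sphere contains no segment, $\dim A_i>d_i$ if $d_i\geq1$.
\end{proof}

\begin{lemma}
\label{flexible}
Let $V$ be flexible, with $k\geq3$ in the similar case. Then $\dim W_R=D-|R|$ for all non-empty $R$, and $\dim(T_i\cap W_{[k]})\geq b_i$. In particular, $1\leq b_i\leq D-k$.
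\end{lemma}
\begin{proof}
In the similar case, $x_1,\dots,x_k$ are affinely independent. In the centered case they are linearly independent: a linear relation can be read off from the Gram matrix, so it would hold throughout $V$ and force some $b_i$ to vanish. This gives $\dim W_R$.

The tangent vectors that do not move $x_{-i}$ form a space of dimension $b_i$, and they do not change $s$. They therefore preserve the distances from $x_i$ to the other points, and in the centered case also to the origin. Hence their $i$-th components lie in $W_{[k]}$.
\end{proof}

For the rest of this section, $V$ is flexible, $d\geq4$, and $k>d/2$. In particular, $3\leq k\leq D-1$.

\subsection{Constant scale}
\begin{proof}[Proof of Theorem~\ref{structure} when $s$ is constant]
We may assume that $G$ is connected. If $i\sim j$, then $1\leq b_i\leq\rk(x_i\mid x_j)\leq d_i-1$. So $d_i\geq2$ for all $i$.

Let $(\tau_1,\dots,\tau_k)$ minimize the function
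\[\frac12\sum_jd_j\tau_j^2+\sum_{\{i,j\}\in E(G)}\tau_i\tau_j-\sum_j\tau_j\]
over the non-negative orthant, and let $R=\{j:\tau_j>0\}$. At the minimum,
\begin{equation}
\label{kkt}
d_j\tau_j+\sum_{i\sim j}\tau_i\geq1\quad\text{for all $j$, with equality for $j\in R$.}
\end{equation}
So assigning $\tau_j$ to the list $x_j$ satisfies~\eqref{primal}, and this list has cost $d_j+\eta b_j$. Write $\deg j$ for the degree of $j$ in $G[R]$. Summing the equalities in~\eqref{kkt} gives $\sum_{j\in R}(d_j+\deg j)\tau_j=|R|$. Hence
\[2p(V)\leq|R|+\sum_{j\in R}(d_j-\deg j+2\eta b_j)\tau_j.\]

For $j\in R$ let $U_j=T_j\cap W_R$. By Lemma~\ref{orthogonal}, $T_j$ is orthogonal to $x_j-x_i$ for each non-neighbor $i$ of $j$. In the centered case it is also orthogonal to $x_j$. So $U_j$ is cut out of $T_j$ by $\deg j$ linear conditions, and $\dim U_j\geq d_j-\deg j$. By Lemma~\ref{flexible}, also $\dim U_j\geq b_j$. Call $j\in R$ \emph{good} if $\deg j<d_j$. Put $\omega_j=(1+2\eta)\tau_j$ for good $j$, and $\omega_j=2\eta\tau_j$ for the other $j\in R$. Then
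\[2p(V)\leq|R|+\Phi,\qquad\text{where}\quad\Phi=\sum_{j\in R}\omega_j\dim U_j.\]

We now shrink the spaces $U_j$ step by step until all are zero. In each step, choose $j$ with $U_j\neq0$. If there are good indices with this property, take $j$ to be one of them with $\tau_j$ largest. Pick $0\neq v\in U_j$ and replace every $U_i$ by $U_i\cap v^\perp$. The chosen vectors are pairwise orthogonal and lie in $W_R$, so there are at most $m:=D-|R|$ steps.

\begin{claim}
\label{step}
A step with chosen index $j$ decreases $\Phi$ by at most $\frac12+2\eta$, unless $d_j=\deg j+1$. In that case it decreases $\Phi$ by at most $\max\{\frac12+2\eta,\,(1+2\eta)\frac{d_j}{2d_j-1}\}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{step}]
Non-adjacent indices have orthogonal spaces by Lemma~\ref{orthogonal}. So only $j$ and its neighbors in $R$ are affected, and each loses at most one dimension. Let $B$ be the set of those among them that are good and have a non-zero space before the step. Put
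\[L=\sum_{i\in B}\tau_i,\qquad L'=\tau_j+\sum_{i\sim j}\tau_i=1-(d_j-1)\tau_j.\]
The decrease is at most $L+2\eta L'$, and $L\leq L'\leq1$. By the choice of $j$ we have $L\leq|B|\tau_j$, and $B$ is empty if $j$ is not good.

If $|B|\leq d_j-1$, then $L\leq\min\{(d_j-1)\tau_j,\,1-(d_j-1)\tau_j\}\leq1/2$. Otherwise $j$ is good and $|B|=d_j=\deg j+1$, so $L=L'\leq d_j\tau_j$. This gives $\tau_j\geq1/(2d_j-1)$, and therefore $L=L'\leq d_j/(2d_j-1)$.
\end{proof}

Since $d_j\geq2$, each step decreases $\Phi$ by at most $\theta:=\frac23(1+2\eta)$, which is $2/3$ or $10/13$. Therefore
\begin{equation}
\label{fixed}
2p(V)\leq D-(1-\theta)m,\qquad m\geq D-k\geq1.
\end{equation}

\textbf{Setting (A).} Here $D=d$, so~\eqref{fixed} suffices if $d$ is even. If $d$ is odd and $m\geq2$, then $2p(V)\leq d-6/13<d-1/3$. If $d$ is odd and $m=1$, then $R=[k]$ and $k=d-1\geq4$. Initially every $U_j$ equals the line $W_R$, so $G$ is complete and there is a single step. By Claim~\ref{step} it decreases $\Phi$ by at most $\max\{\frac12+\frac2{13},\,\frac{15}{13}\cdot\frac47\}<\frac23$. Again $2p(V)<d-1/3$.

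\textbf{Setting (B).} Here $m\geq4$, so $2p(V)\leq d-1/3\leq2\gamma$. Suppose that $p(V)=\gamma$. Then $m=4$, so $R=[k]$, and the first step decreases $\Phi$ by exactly $2/3$. By the proof of Claim~\ref{step}, the chosen index $j$ has $d_j=2$ and a single neighbor $i$, and $\tau_i=\tau_j=1/3$. Since $d_i\geq2$, the equality~\eqref{kkt} for $i$ shows that $j$ is the only neighbor of $i$. This is impossible, as $G$ is connected and $k\geq3$.

\textbf{Setting (C).} Here $m\geq6$, so $2p(V)\leq d+1-18/13<d-1/3$.

\textbf{Setting (D).} Here~\eqref{fixed} gives $p(V)\leq d/2+(k-d+2)/6$. This is at most $d/2$ if $k\leq d-2$. Otherwise it is at most $kd/(d+k-2)$, because
\begin{equation}
\label{identity}
\frac{kd}{d+k-2}=\frac d2+\frac{d}{2(d+k-2)}(k-d+2)\qquad\text{and}\qquad\frac{d}{2(d+k-2)}\geq\frac14.\qedhere
\end{equation}
\end{proof}

\subsection{Varying scale}
\begin{proof}[Proof of Theorem~\ref{structure} when $s$ is not constant]
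We are in the similar case, and $\rk(s)=1$. Put
\[\lambda=\frac{d}{d+k-2},\qquad\xi=\eta(d+1-k),\qquad\kappa=1+\frac{\xi}{d-2}.\]
By Lemma~\ref{flexible}, $\eta b_i\leq\xi$ for all $i$.

\begin{claim}
\label{varying}
$p(V)\leq\kappa k\lambda$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{varying}]
By linear programming duality, $p(V)=Y:=\sum_jy_j$ for some $y_j\geq0$ that satisfy $\sum_jI(\phi;x_j)y_j\leq c(\phi)$ for every list $\phi$ of positive rank. Call $j$ \emph{tied} if $\rk(s\mid x_j)=0$, and \emph{free} otherwise. Let $Y_0$ be the sum of $y_j$ over all tied $j$, and let $Y_j=\sum_{l\sim j}y_l$ for $j\in[k]$.

We use three kinds of lists. Recall that any two entries determine $s$; as $k\geq3$, this gives $\rk(s\mid x_{-i})=0$ for all $i$. So the list $s$ yields $Y_0\leq1$. Next, if $j$ is free and $l\neq j$, then
\[I((x_j,s);x_l)=d_j+1+d_l-\rk(x_j,x_l)=1+I(x_j;x_l).\]
Hence the list $(x_j,s)$ yields
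\begin{equation}
\label{single}
(d_j-1)y_j+Y+Y_j\leq d_j+1+\xi\qquad\text{for free }j.
\end{equation}
Finally, let $i,j$ be distinct and non-adjacent with $d_i=d$, so that $\rk(x_i,x_j)=d+d_j$. For $l\notin\{i,j\}$, fixing $x_j$ and $x_l$ confines $x_i$ to a $(d-2)$-dimensional sphere. So $\rk(x_i,x_j\mid x_l)\leq d_j+d-2$, that is, $I((x_i,x_j);x_l)\geq2$. The list $(x_i,x_j)$ therefore yields
\begin{equation}
\label{pair}
(d-2)y_i+(d_j-2)y_j+2Y\leq d+d_j+2\xi.
\end{equation}

If no index is free, then $Y\leq1$ and we are done. If $y_j>1$ for some free $j$, then~\eqref{single} gives $Y\leq2+\xi$. Since $\xi\leq k/13\leq k-2$, we have $2+\xi\leq k(d+\xi)/(d+k-2)\leq\kappa k\lambda$, and we are done again. So we may assume that $y_j\leq1$ for all free $j$. For such $j$, inequalities~\eqref{single} and~\eqref{pair} stay true when $d_j$ is replaced by any larger number. After dividing all the $y_j$ by $\kappa$, we have $Y_0\leq1$ and
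\begin{align}
(h-1)y_j+Y+Y_j&\leq h+1&&\text{for free $j$ and $h\geq\max\{d_j,d-3\}$,}\label{single2}\\
(d-2)(y_i+y_j)+2Y&\leq2d&&\text{for free non-adjacent $i\neq j$ with $d_i=d$.}\label{pair2}
\end{align}
It remains to show that now $Y\leq k\lambda$. Let $i$ be a free index with $y_i$ largest.

\textbf{Case 1: some tied index $l$ is not adjacent to $i$.}
We have $1\leq b_l\leq\rk(x_l\mid s)=d_l-1$. By Lemma~\ref{orthogonal}, $d_i+1+d_l\leq\dim A_i+\dim A_l\leq d$, so $d_i\leq d-3$. Apply~\eqref{single2} with $h=d-3$, and use $y_i\geq(Y-1)/(k-1)$. Since $d\leq2k-1$, we get
\[Y\leq\frac{dk-2k-2}{d+k-5}=k\lambda-\frac{(k-2)(2k+2-d)}{(d+k-2)(d+k-5)}\leq k\lambda.\]

\textbf{Case 2: tied indices exist, and all of them are adjacent to $i$.}
Then $Y_i\geq Y_0$ and $y_i\geq(Y-Y_0)/(k-1)$. Now~\eqref{single2} with $h=d$ gives
\[(d+k-2)Y\leq(d+1)(k-1)+(d-k)Y_0\leq dk-1.\]

\textbf{Case 3: all indices are free.}
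Suppose that $Y>k\lambda$. Then $y_i>\lambda$ and $d-Y<(d-2)\lambda$. So~\eqref{single2} fails for $i$ with $h=d-1$, which means that $d_i=d$. By~\eqref{pair2}, every non-neighbor $j\neq i$ satisfies $y_i+y_j<2\lambda$, and hence $y_j<\lambda$. By~\eqref{single2} with $h=d$,
\[y_i+Y_i\leq1+(d-Y)-(d-2)y_i<1<2\lambda.\]
Group $i$ with all its neighbors if it has any, and with one other index otherwise. The $y$-values in this group sum to less than $2\lambda$. At most $k-2$ indices remain, and each has $y_j<\lambda$. Thus $Y<k\lambda$, a contradiction.
\end{proof}

In setting (D), Claim~\ref{varying} gives $p(V)<\gamma$ at once. In settings (B) and (C), put $a=d-k$. By~\eqref{identity}, $k\lambda\leq d/2-(a-2)/4$. In setting (B) we have $\kappa=1$ and $a\geq3$, so $p(V)\leq d/2-1/4<\gamma$. In setting (C) we have $a\geq5$ and $\kappa-1\leq(a+1)/(12d)$, so
\[p(V)\leq\frac d2-\frac{a-2}{4}+\frac{a+1}{24}\leq\frac d2-\frac12<\gamma.\qedhere\]
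\end{proof}

\section{The number of regular $(k-1)$-simplices}
\label{sec:number}
\subsection{A bound on the weight}
The next lemma relates the price of a stratum to counting.

\begin{lemma}
\label{round}
Let $V$ be a flexible stratum of complexity at most $\beta$, let $\cF\subseteq V$ be a family, and let $t\geq1$. There is a family $\cF'\subseteq\cF$ with one of the following properties:
\begin{enumerate}[(i)]
\item $\cF'$ lies in a stratum of dimension less than $\dim V$ and complexity $O_{\beta,t}(1)$, and $w(\cF)=O_{\beta,t}(w(\cF'))$;
\item $N(\cF')\leq C_0N(\cF)/t$ and $w(\cF)\leq C_0t^{p(V)}w(\cF')$, where $C_0=O_\beta(1)$ does not depend on $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first describe a step associated with one list $\phi$ of rank $e\geq1$ and a number $u\geq1$. Discarding redundant components, we may assume that $\phi:V\to\RR^e$ is a submersion. This changes none of the ranks involved. Apply Lemma~\ref{partition} to the multiset $\phi(\cF)$ to get a polynomial $g$.

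Suppose that $g\circ\phi$ vanishes on at least half of $\cF$. Its zero set in $V$ has smaller dimension and complexity $O_{\beta,u}(1)$. By Lemmas~\ref{strata} and~\ref{prune}, some subfamily of weight $\Omega_{\beta,u}(w(\cF))$ lies in one stratum of this zero set. In this event we say that the step \emph{stops}.

Otherwise, for each component $O$ of $\{g\neq0\}$, let $\cF_O=\cF\cap\phi^{-1}(O)$. There are $O(u^e)$ such sets, each has size $O(u^{-e}|\cF|)$, and together they contain at least half of $\cF$. So $\Omega(u^e)$ of them have size $\Omega(u^{-e}|\cF|)$. Let $\psi$ be one of the $2k$ lists $x_j$ and $x_{-j}$. The image under $\phi$ of a fiber of $\psi|_V$ has complexity $O_\beta(1)$ and dimension at most $\rk(\phi\mid\psi)$. By Lemma~\ref{partition},
\[\sum_O|\psi(\cF_O)|=O_\beta\big(u^{\rk(\phi\mid\psi)}|\psi(\cF)|\big).\]
By Markov's inequality, one of the sets $\cG=\cF_O$ of size $\Omega(u^{-e}|\cF|)$ satisfies
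\[|\psi(\cG)|=O_\beta\big(u^{-I(\phi;\psi)}|\psi(\cF)|\big)\]
for all $2k$ lists $\psi$ simultaneously. In particular, $|\cG|/|\pi_{-j}(\cG)|=\Omega_\beta(u^{-\rk(\phi\mid x_{-j})}M_j(\cF))$. Lemma~\ref{prune} now gives a family $\cG'\subseteq\cG$ with
\[w(\cG')=\Omega_\beta\big(u^{-c(\phi)}w(\cF)\big)\qquad\text{and}\qquad|\pi_j(\cG')|=O_\beta\big(u^{-I(\phi;x_j)}|\pi_j(\cF)|\big)\quad\text{for all }j.\]

Take an optimal solution $(\tau_\phi)$ of the program defining $p(V)$. Its entries are bounded in terms of $d$ and $k$. Perform one step for each list $\phi$ in turn, with $u=t^{\tau_\phi}$, always on the family produced by the previous step. If some step stops, we obtain (i). If none does, multiplying the estimates and using~\eqref{primal} gives (ii).
\end{proof}

\begin{theorem}
\label{weight}
In each of the settings (A)--(D), every family satisfies $w(\cF)=O(N(\cF)^\gamma)$. The implied constant depends only on $d$, $k$, and $\gamma$.
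\end{theorem}
\begin{proof}
We use induction on $k$, for all settings and dimensions together. Write $N=N(\cF)$. If $k\leq d/2$, then $w(\cF)=|\cF|\leq N^{\lfloor d/2\rfloor}\leq N^\gamma$. So let $k>d/2$.

The complexity of $\Sigma$ is bounded in terms of $d$ and $k$. By Lemmas~\ref{strata} and~\ref{prune}, it is therefore enough to prove $w(\cF)=O_\beta(N^\gamma)$ for families in a stratum $V$ of complexity at most $\beta$. We do this by a second induction, on $\dim V$, for all $\beta$ together. Strata of dimension $0$ fall under Case~1. By Theorem~\ref{structure}, the following cases are exhaustive.

\textbf{Case 1: $b_i=0$ for some $i$.}
The fibers of $\pi_{-i}$ on $V$ have dimension $0$ and bounded complexity, so they have $O_\beta(1)$ points. Thus $|\cF|=O_\beta(|\pi_{-i}(\cF)|)$ and $M_i(\cF)=O_\beta(1)$. The other $M_j$ do not decrease under $\pi_{-i}$. Hence $w(\cF)=O_\beta(w(\pi_{-i}(\cF)))$, and the induction on $k$ applies.

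\textbf{Case 2: $V$ is flexible and $d\leq3$.}
We are in setting (A). By Lemma~\ref{flexible}, $d/2<k\leq d-1$, so $d=3$ and $k=2$, and the two entries are linearly independent. Rescale both entries to unit length. Lemma~\ref{sphere} then gives $w(\cF)=|\cF|=O(N^{4/3})$, and $f(3)=4/3$.

\textbf{Case 3: $V$ is flexible, $s$ is constant, and $G$ is disconnected.}
Split $[k]$ into non-empty sets $P$ and $Q$ with no edge between them. By Lemma~\ref{orthogonal}, the spaces $A_P=\sum_{i\in P}A_i$ and $A_Q=\sum_{j\in Q}A_j$ are orthogonal, and their dimensions $d',d''$ are at least $2$. In particular, $d'+d''\leq d$.

Fix $j\in Q$ and a point $o\in\pi_j(V)$. By Lemma~\ref{orthogonal}, all distances among $o$ and the points $x_i$, $i\in P$, are constant on $V$. So the vectors $x_i-o$, $i\in P$, have a constant Gram matrix. Their components orthogonal to $A_P$ are constant. Hence their components in $A_P$ also have a constant Gram matrix, and the component of $x_i-o$ determines $x_i$. This identifies the projection $\cF_P$ of $\cF$ onto the entries in $P$ with a family in the centered case in dimension $d'$. The same holds for $\cF_Q$ in dimension $d''$.

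Apply the induction hypothesis in setting (A) to both families. We have $|\cF|\leq|\cF_P||\cF_Q|$, and projection does not decrease the numbers $M_i$. So there is a set $E\subseteq[k]$ with $|E|\leq\lceil d'/2\rceil+\lceil d''/2\rceil$ and
\[|\cF|\prod_{i\notin E}M_i(\cF)^\eta=O\big(N^{f(d')+f(d'')}\big).\]
If $d'$ or $d''$ is even, then $|E|\leq\lceil d/2\rceil$ and $f(d')+f(d'')\leq f(d)$, as required. If both are odd, then $|E|\leq\lceil d/2\rceil+1$ and $f(d')+f(d'')\leq f(d)-1/3$. Removing one index from $E$ costs a factor of at most $N^\eta\leq N^{1/3}$. In either case $w(\cF)=O(N^{f(d)})=O(N^\gamma)$.

\textbf{Case 4: $V$ is flexible and $p(V)<\gamma$.}
Only finitely many prices occur, so $p(V)\leq\gamma-\delta$ for some $\delta=\delta(d,k,\gamma)>0$. Let $C_0$ be as in Lemma~\ref{round}, and fix $t>C_0$ with $C_0^{1+\gamma}t^{-\delta}\leq1$. By the induction on $\dim V$, there is a constant $C_1=C_1(\beta,d,k,\gamma)$ such that $w(\cF)\leq C_1N^\gamma$ whenever property (i) of that lemma occurs.

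We show by induction on $N$ that the same bound holds for all families in $V$. If property (ii) occurs, then $N(\cF')<N$, and so
\[w(\cF)\leq C_0t^{\gamma-\delta}\cdot C_1(C_0N/t)^\gamma\leq C_1N^\gamma.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{similar}}
The similar copies of $\Delta$ in an $n$-point set, with their vertices suitably ordered, form a family $\cF$ with $N(\cF)\leq n$, unless there are none. So items (i) and (iii) are Theorem~\ref{weight} in settings (B) and (D).

For item (ii), let $d\geq142$. Call a set of tuples \emph{$M$-thick} if all its fibers, in all directions, have at least $M$ elements. For $d-5\leq k\leq d$ put
\[K_k=\frac{\lfloor d/2\rfloor-5}{13}-(k-d+5).\]
Since $\lfloor d/2\rfloor\geq71$, we have $K_k>d-k$.

\begin{claim}
\label{thick}
Let $d-5\leq k\leq d$ and $M\geq1$. In the similar case, every $M$-thick family $\cF$ with $N(\cF)\leq n$ has size $O(n^{f(d)}M^{-K_k})$.
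\end{claim}
\begin{proof}[Proof of Claim~\ref{thick}]
For $k=d-5$, at least $\lfloor d/2\rfloor-5$ indices lie outside any set $E$ in the definition of the weight. So with $\eta=1/13$ we have $w(\cF)\geq|\cF|M^{K_k}$, and Theorem~\ref{weight} applies in setting (C).

Now let $k>d-5$ and use induction on $k$. Put $\cF_0=\cF$. Obtain $\cF_{l+1}$ from $\cF_l$ by repeatedly deleting fibers with fewer than $2^{l+1}M$ elements, until none is left. Then $\cF_l$ is $2^lM$-thick, and so is each projection $\pi_{-i}(\cF_l)$. Also $\cF_l$ is empty for large $l$. At most $|\pi_{-i}(\cF_l)|$ fibers are deleted in direction $i$, so the induction hypothesis gives
\[|\cF_l\setminus\cF_{l+1}|\leq2^{l+1}M\sum_{i=1}^k|\pi_{-i}(\cF_l)|=O\big(n^{f(d)}(2^lM)^{1-K_{k-1}}\big).\]
Since $1-K_{k-1}=-K_k<0$, summing over $l\geq0$ proves the claim.
\end{proof}

Every family is $1$-thick, so Claim~\ref{thick} and item (i) prove item (ii) for $k\leq d$. If $k=d+1$, then the first $d$ vertices of a similar copy of $\Delta$ leave at most two positions for the last one. So this case follows from the case $k=d$.\qed

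\subsection{Proof of Theorem~\ref{main}}
For $k\leq r$ the statement is Theorem~\ref{old}. Let $r<k\leq2r$. Then $\binom rk=0$, and the upper bounds $O(n^{r+1/3})$ and $O(n^r)$ follow from Theorem~\ref{similar}(i) and (ii).

For the lower bounds we recall the Lenz construction, as in~\cite{FK21}. In $\RR^{2r}$, take the unit circles in $r$ pairwise orthogonal planes through the origin. On each circle place the vertices of $\lfloor n/(4r)\rfloor$ inscribed squares with no common vertex. Choose an orthogonal pair on each of $k-r$ circles and a single point on each of the others. There are $\Omega(n^r)$ such choices. Each gives $k$ pairwise orthogonal unit vectors, and hence a regular $(k-1)$-simplex.

In $\RR^{2r+1}$, keep $r-1$ of the circles. On the unit sphere of the remaining three-dimensional subspace, place $\lfloor n/r\rfloor$ points with $\Omega(n^{4/3})$ orthogonal pairs, using Lemma~\ref{sphere}. Choose one such pair. Since $r-1\leq k-2\leq2(r-1)$, we can complete it to $k$ pairwise orthogonal vectors by taking one point or one orthogonal pair from each circle. This can be done in $\Omega(n^{r-1})$ ways, which gives $\Omega(n^{r+1/3})$ regular $(k-1)$-simplices.\qed

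\end{document}
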